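\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QF}{\mathcal{Q\!F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Constant mean curvature surfaces in quasi-Fuchsian manifolds]
{On Constant Mean Curvature Surfaces in Quasi-Fuchsian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


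\begin{abstract}
We prove that for $0.95\le |H|<1$ every Jordan curve in the sphere at infinity of $\HH^3$ is spanned by exactly one surface of constant mean curvature $H$. As a consequence, in every quasi-Fuchsian manifold of every genus, the closed surfaces with mean curvatures in this range foliate a region which contains all points at distance at least $1.84$ from the convex core. We also find a sharp transition at $H_0=0.6522\ldots$, a constant attached to Euler's figure-eight elastica. For $|H|>H_0$ all such surfaces lie at a bounded Hausdorff distance, depending only on $H$, from a boundary component of the convex core. For $0<|H|<H_0$ this bound and uniqueness both fail.
\end{abstract}

\maketitle

\section{Introduction}

A quasi-Fuchsian manifold $M$ is diffeomorphic to $S\times\R$, with $S$ a closed surface of genus at least two, and it is natural to look for a product structure which is singled out by the hyperbolic metric. Thurston asked how far closed surfaces of constant mean curvature provide one, and he conjectured that they foliate $M$ when $M$ is almost-Fuchsian (see \cite{HW13,CMS24}). Huang and Wang (\cite{HW13}) gave an example of a quasi-Fuchsian manifold with no such foliation. In the positive direction, Choudhury, Mazzoli and Seppi (\cite{CMS24}) obtained a foliation when $M$ is close to the Fuchsian locus. For a general $M$, Mazzeo and Pacard (\cite{MP11}, see also \cite{Qui20}) foliated a neighborhood of infinity by a perturbation argument; the size of that neighborhood is not explicit, and it depends on $M$. In this paper we show that a definite, explicit part of Thurston's foliation is present in \emph{every} quasi-Fuchsian manifold.

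Throughout, the mean curvature is the average of the principal curvatures, which is half of the quantity used in \cite{HW13}. On the boundary of a region we use the outer normal, so that balls have mean curvature greater than $1$. A surface which separates the two ends of $M$ is regarded as the boundary of the side containing the negative end.

\begin{theorem}\label{thm:foliation}
Let $M$ be any quasi-Fuchsian manifold. For each $H$ with $\frac{19}{20}\le|H|<1$, there is exactly one closed connected embedded surface $\Sigma_H$ of constant mean curvature $H$ which separates the two ends of $M$. It is convex and isotopic to $S$. The surfaces $\Sigma_H$ smoothly foliate the complement of the open region between $\Sigma_{-19/20}$ and $\Sigma_{19/20}$, and this region lies within distance $\frac12\log 39<1.84$ of the convex core.
\end{theorem}

Behind this is a uniqueness theorem for the asymptotic Plateau problem, in which no group appears.

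\vskip 0.1in
{\bf Definition:} {\it Let $\Lambda\subset S^2_\infty$ be a Jordan curve, with complementary discs $\Omega_-$ and $\Omega_+$. An $H$-surface spanning $\Lambda$ is a smooth properly embedded surface of constant mean curvature $H$ which bounds a closed region $K\subset\HH^3$, such that $K$ contains a neighborhood of each point of $\Omega_-$ and misses a neighborhood of each point of $\Omega_+$.}
\vskip 0.1in

\begin{theorem}\label{thm:plateau}
If $\frac{19}{20}\le|H|<1$, then every Jordan curve in $S^2_\infty$ is spanned by exactly one $H$-surface. It is a convex disc, and its principal curvatures differ from $H$ by at most $\sqrt{1-H^2}$.
\end{theorem}

Nothing is assumed about the regularity or the shape of the curve, nor about the topology or the stability of the surface. Existence results for this problem go back to \cite{And83,Ton96}. Uniqueness results were known for special curves, such as star-shaped ones (\cite{GS00}), and among minimizers for generic curves (\cite{Cos06}). For $H=0$ uniqueness fails badly (\cite{And83,HW15,HLS23}).

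Some lower bound on $|H|$ is necessary. Let $\mathbf K$ and $\mathbf E$ be the complete elliptic integrals, let $k_0$ be the modulus for which $\mathbf K(k_0)=2\mathbf E(k_0)$, and put
\[
H_0=2k_0^2-1=0.6522\ldots .
\]
Exchanging $\Omega_-$ and $\Omega_+$ changes the sign of $H$, so from now on we take $H>0$.

\begin{theorem}\label{thm:threshold}
Let $0<H<1$.
\begin{enumerate}
\item If $H>H_0$, there is a constant $D(H)$ with the following property. Every $H$-surface spanning a Jordan curve $\Lambda$ lies at Hausdorff distance at most $D(H)$ from the boundary component of the convex hull of $\Lambda$ which faces $\Omega_+$.
\item If $H<H_0$, there is no such constant, even for lifts of closed surfaces in quasi-Fuchsian manifolds. Moreover, some quasi-Fuchsian manifold contains two distinct closed connected embedded surfaces of constant mean curvature $H$ which separate its ends.
\end{enumerate}
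\end{theorem}

Theorems \ref{thm:foliation} and \ref{thm:plateau} rest on a chord-arc estimate, proved by a maximum principle for pairs of points. We learned this technique from the work of Huisken (\cite{Hui98}), Andrews and Bryan (\cite{AB11}) and Brendle (\cite{Bre13}). Our estimate is modeled on Goluzin's two-point inequality for univalent functions, and the curvature bound it yields plays the role of the Kraus--Nehari bound on the Schwarzian derivative (see \cite{Dur83}). In the same analogy, Theorem \ref{thm:threshold}(1) is a version of Koebe's one-quarter theorem. The linked barriers used for Theorem \ref{thm:threshold}(2) are adapted from \cite[\S4]{HW13}.

Let us say what remains open. The constant $H_0$ is sharp for Theorem \ref{thm:threshold}(1), but for uniqueness we only show that the best constant lies between $H_0$ and $0.95$. We do not settle Thurston's conjecture; Theorem \ref{thm:foliation} reduces it to the range $|H|<0.95$.

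\subsection*{Plan of the paper}
Preliminary facts are collected in \S\ref{sec:prelim}. In \S\ref{sec:large} we prove the chord-arc estimate, and then Theorems \ref{thm:plateau} and \ref{thm:foliation}. Theorem \ref{thm:threshold} is proved in \S\ref{sec:threshold}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Convex hulls and quasi-Fuchsian manifolds}\label{subsec:qf}
We refer to \cite{EM87,Mar16} for this subsection. We write $\Ncal_r(X)$ for the closed $r$-neighborhood of $X\subset\HH^3$, and $\partial_\infty X$ for its asymptotic boundary. The convex hull $C(E)$ of a compact set $E\subset S^2_\infty$ depends continuously on $E$ in the Hausdorff topology of the closed ball. Each point of $\partial C(E)$ lies within distance $1$ of a geodesic with endpoints in $E$. For a Jordan curve $\Lambda$, the surface $\partial C(\overline\Omega_-)$ is the boundary component of $C(\Lambda)$ facing $\Omega_+$. If $K$ is a closed convex set with smooth boundary, the outer normal rays give a homeomorphism from $\partial K$ onto $S^2_\infty\setminus\partial_\infty K$.

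The quasi-Fuchsian space $\QF(S)$ is connected. On it, the sets $\overline\Omega_\pm$ vary continuously, and the orbit maps $\pi_1(S)\to\HH^3$ are quasi-isometric embeddings with locally uniform constants.

We will use a classical construction (see \cite[\S4.2]{HW13}; compare \cite[\S5]{BL20}). Cover a smooth Jordan curve by a closed chain of small round discs, consecutive ones meeting orthogonally, and take an orientation preserving torsion free subgroup of finite index in the group generated by the reflections in their boundary circles. This is a quasi-Fuchsian group. Its limit set lies in the chain and separates the two components of the complement of the chain. A given compact subset of the closed ball which misses the curve is disjoint from all of its translates, provided the discs are small enough.

Every continuum $E\subset S^2_\infty$ is a Hausdorff limit of closed smooth discs, namely thickened trees. Hence $E$ is also a Hausdorff limit of sets $\overline\Omega_-$ belonging to quasi-Fuchsian groups.

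\subsection{Surfaces of constant mean curvature}\label{subsec:cmc}
If two regions are nested near a common boundary point, then the inner one has mean curvature at least that of the outer one there. If both mean curvatures equal the same constant, the two boundary components through the point coincide.

Let $K$ be a region whose boundary has constant mean curvature $H\in(0,1)$, let $U=\HH^3\setminus K$, and put $r_H=\tanh^{-1}H$. If $f$ is the signed distance from a plane, then $\{f\le r\}$ has mean curvature $\tanh r$. Therefore
\begin{equation}\label{eq:mp}
\begin{gathered}
f|_K \text{ has no local maximum where } f>r_H,\\
f|_{\overline U} \text{ has no local minimum where } f<r_H .
\end{gathered}
\end{equation}
Applying the first statement to half-spaces whose closures miss $\partial_\infty K$, we find
\begin{equation}\label{eq:outer}
K\subset\Ncal_{r_H}\big(C(\partial_\infty K)\big).
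\end{equation}
If $\partial K$ spans a Jordan curve, the second statement gives
\begin{equation}\label{eq:inner}
\Ncal_{r_H}\big(C(\Delta)\big)\subset K\quad\text{for every closed round disc }\Delta\subset\Omega_- .
\end{equation}
We also recall that $\HH^3$ contains no closed surface of constant mean curvature $H\in(-1,1)$.

\section{Geometry of Surfaces of Large Mean Curvature}\label{sec:large}

\subsection{A chord-arc estimate}
In this subsection we fix $H\in[\frac{19}{20},1)$ and put
\[
\eps=\sqrt{1-H^2},\qquad \alpha=\sqrt{H\eps}.
\]
Then
\begin{equation}\label{eq:const}
H/\eps>3.04,\qquad 3\eps^2\le\alpha^2\le\tfrac13,\qquad (H+\eps)^2=1+2\alpha^2 .
\end{equation}
Let $u=u(T)$ be the solution of
\[
u'=s(u):=\sqrt{1-2u^2+u^3},\qquad u(0)=0 .
\]
It is concave, since $u''=-2u+\frac32u^2$, and it reaches the value $1$ at a finite time $T_*$. We set $u=1$ after that time, and we define
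\begin{equation}\label{eq:psi}
\psi(t)=\frac{u(\alpha t)}{\alpha}=t-\frac{\alpha^2}{3}t^3+\frac{\alpha^3}{8}t^4+O(t^5).
\end{equation}
We first record the numerical facts that we need.

\begin{lem}\label{lem:num}
Let $T>0$, $u=u(T)$, $s=s(u)$ and $\theta=(u/T)^3e^{-7T^2/3}$. Then
\begin{enumerate}
\item $s\le1-\frac23u^2$;
\item if $u\le\frac35$, then $s\ge e^{-u^2}$ and $T\le u(1+\frac5{12}u^2)\le1.15\,u$;
\item $1-s+(1-\frac38u)^2(1-\theta s)<1.52\,u$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $(1-\frac23u^2)^2-s^2=u^2(\frac23-u+\frac49u^2)>0$.

(2) By Taylor's formula, $s^2-e^{-2u^2}\ge u^3(1-2u+\frac43u^3-\frac23u^5)$. The last factor is decreasing, and it is positive at $u=\frac35$. Hence $T\le\int_0^ue^{v^2}dv$, and we use $e^{v^2}\le1+\frac54v^2$ for $0\le v\le\frac35$.

(3) Let $u\ge\frac35$. Since $s^2=(1-u)(1+u-u^2)$, we have $s\ge\frac74(1-u)$. So the left side is at most $\frac14+u+\frac9{64}u^2$. This convex function is less than $1.52u$ at $u=\frac35$ and at $u=1$.

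Let $u\le\frac35$. By (2),
\[
\theta s\ge\exp\Big(-\big(1+\tfrac54+\tfrac73(1.15)^2\big)u^2\Big)\ge e^{-5.4u^2}\ge1-\tfrac32u .
\]
For the last step put $w=\frac32u$: the function $(1-w)e^{2.4w^2}$ equals $1$ at $w=0$, and its only local maximum in $(0,1)$, at $w=0.704\ldots$, is less than $0.98$. Since $1-s\le u^2$, the left side of (3) is at most
\[
u^2+\tfrac32u\big(1-\tfrac38u\big)^2=\tfrac32u+\tfrac1{128}u^2(27u-16)<1.52\,u. \qedhere
\]
\end{proof}

We now use the hyperboloid model $\HH^3\subset\R^{3,1}$. Let $\Sigma$ be a properly embedded disc of constant mean curvature $H$, bounding a region $K$. We denote by $N$ its outer normal, by $A=dN$ its shape operator, and by $H\pm\mu$ its principal curvatures, where $\mu\ge0$. The Gaussian curvature of $\Sigma$ is $-(\eps^2+\mu^2)$, so the intrinsic distance $d_\Sigma$ is smooth off the diagonal. For $p,q\in\Sigma$ we put
\[
x(p,q)=\tfrac12|p-q|=\sinh\big(\tfrac12d_{\HH^3}(p,q)\big),\qquad t(p,q)=\tfrac12d_\Sigma(p,q),
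\]
and we consider the condition
\begin{equation}\label{eq:CA}
x(p,q)\ge\psi\big(t(p,q)\big)\qquad\text{for all }p,q\in\Sigma .
\end{equation}
A unit speed geodesic $\gamma$ of $\Sigma$ with normal curvature $\kappa$ satisfies $\gamma''=\gamma-\kappa N$. Hence
\begin{equation}\label{eq:taylor}
x\big(\gamma(t),\gamma(-t)\big)=t-\frac{\kappa(0)^2-1}{6}\,t^3+O(t^5).
\end{equation}

\begin{pro}\label{pro:CA}
If $\Sigma$ satisfies \eqref{eq:CA}, then $\mu<\eps$ everywhere, $K$ is convex, and the inequality in \eqref{eq:CA} is strict whenever $p\ne q$.
\end{pro}

\begin{proof}
Comparing \eqref{eq:psi} with \eqref{eq:taylor}, including the terms of order four, we find $\kappa^2<1+2\alpha^2=(H+\eps)^2$ in every direction. So $\mu<\eps$, the principal curvatures are positive, and $K$ is convex.

Suppose that equality holds at $p\ne q$. We write $T=\alpha t$, $u=u(T)=\alpha x$ and $s=s(u)=\psi'(t)$. Then
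\begin{equation}\label{eq:psi2}
x\psi''=-2u^2+\tfrac32u^3 .
\end{equation}
If $T\ge T_*$, we arrange this by replacing $\psi$ near $t$ with a smooth function which touches it from below. Let $\gamma:[-t,t]\to\Sigma$ be the geodesic from $q$ to $p$.

\vskip 0.1in
\noindent
Step $(1)$: {\it The first variation}.
\vskip 0.1in

Let $\xi=(p-q)/2x$, a unit vector with $\ip{\xi}{p}=x=-\ip{\xi}{q}$. Put $e_1=\gamma'(t)$ and $\bar e_1=-\gamma'(-t)$. Let $e_2$ and $\bar e_2$ be the values at $p$ and $q$ of a parallel unit field normal to $\gamma$ in $\Sigma$. Since $x-\psi(t)$ is critical at $(p,q)$, the projections of $\xi$ to $T_p\Sigma$ and $T_q\Sigma$ are $se_1$ and $-s\bar e_1$. By convexity it follows that
\[
\ip{\xi}{N(p)}=n=-\ip{\xi}{N(q)},\qquad\text{where } n=\sqrt{1+x^2-s^2}.
\]
We put
\[
c=\frac{n}{\sqrt{1+x^2}},\qquad k=\frac nx=\sqrt{1+\alpha^2(2-u)},\qquad z=k-H>0.
\]
Since $(H+\eps)^2-k^2=H\eps u$ and $H\ge3\eps$, we have
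\begin{equation}\label{eq:z}
z\le\eps\big(1-\tfrac38u\big).
\end{equation}

The reflection $\Rcal$ in $\xi^\perp$ takes $q$ to $p$. The frames $(e_1,e_2,N(p))$ and $(\Rcal\bar e_1,\Rcal\bar e_2,\Rcal N(q))$ of $T_p\HH^3$ have the same orientation, and the projection of $\xi$ to $T_p\HH^3$ has components $(s,0,n)$ in both. So the two frames differ by a rotation about this vector, through some angle $\chi$. Let $v^\perp$ denote the projection of $v$ to $\xi^\perp$. From $\ip{v^\perp}{w^\perp}=\ip{v}{\Rcal w}+\ip{v}{\xi}\ip{w}{\xi}$ we obtain
\begin{equation}\label{eq:matrix}
\big[\ip{e_i^\perp}{\bar e_j^\perp}\big]=
\begin{pmatrix}
1-s^2-c^2(1-\cos\chi)&-c\sin\chi\\
c\sin\chi&\cos\chi
\end{pmatrix}.
\end{equation}

\vskip 0.1in
\noindent
Step $(2)$: {\it The second variation}.
\vskip 0.1in

Let $Y$ and $Z$ solve the Jacobi equation $y''=(\eps^2+\mu^2)y$ along $\gamma$, with $Y(\pm t)=1$, $Z(-t)=0$ and $Z'(-t)=1$. Put
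\[
j=\tfrac12\big(Y'(t)-Y'(-t)\big)=\frac12\int_{-t}^t(\eps^2+\mu^2)Y,\qquad J=Z(t).
\]
We claim that
\begin{equation}\label{eq:second}
\psi''+sj\le2x-2Hn .
\end{equation}

For $v=v_1e_1+v_2e_2$ and $w=w_1\bar e_1+w_2\bar e_2$, the Hessians on $\Sigma\times\Sigma$ in the direction $(v,w)$ are
\begin{align*}
\Hess x&=\frac x2\big(|v|^2+|w|^2\big)-\frac n2\big(\ip{Av}{v}+\ip{Aw}{w}\big)+\frac{\ip{v^\perp-w^\perp}{v^\perp-w^\perp}}{4x},\\
\Hess\psi(t)&=\frac{\psi''}4(v_1+w_1)^2+\frac s2\Big(a_pv_2^2+a_qw_2^2-\frac2Jv_2w_2\Big).
\end{align*}
The last bracket is the index form of $\gamma$, so $a_p+a_q-2/J=2j$. We add the values of $\Hess(x-\psi(t))\ge0$ in the two directions
\[
(e_1,\ \cos\vartheta\,\bar e_1+\sin\vartheta\,\bar e_2),\qquad(e_2,\ -\sin\vartheta\,\bar e_1+\cos\vartheta\,\bar e_2).
\]
Using \eqref{eq:matrix}, we find for every $\vartheta$ that
\[
0\le2x-2Hn-\psi''-sj+\frac{G(\vartheta)}{2x},
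\]
where, with $\omega=1-\cos\chi$ and $b=2-s^2+x\psi''-2xs/J$,
\[
G(\vartheta)=b(1-\cos\vartheta)+(1+c^2)\,\omega\cos\vartheta+2c\sin\chi\sin\vartheta .
\]
The minimum of $G$ is
\[
b-\sqrt{b^2+2\omega\big(4c^2-b(1+c^2)\big)+\omega^2(1-c^2)^2}\ .
\]
This is not positive if $b\le2c^2$. By \eqref{eq:psi2}, $x\psi''\le0$, and $c^2=1-s^2/(1+x^2)$. So it is enough to show that
\begin{equation}\label{eq:twist}
\frac{2s^2}{1+x^2}\le s^2+\frac{2xs}J .
\end{equation}
By \eqref{eq:const}, $x^2\ge3u^2$, so \eqref{eq:twist} is clear if $u\ge\frac35$. Suppose $u\le\frac35$. We have $\eps^2+\mu^2\le\frac23\alpha^2$, and $\sinh y\le ye^{y^2/6}$ for $y\ge0$. So Sturm comparison and Lemma \ref{lem:num}(2) give $J\le2te^{4T^2/9}\le2te^{u^2}$. Also $x\ge st$, because $\psi$ is concave. Thus the right side of \eqref{eq:twist} is at least $s^2(2-u^2)$, and $(2-u^2)(1+3u^2)\ge2$. This proves \eqref{eq:twist}, and hence \eqref{eq:second}.

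By \eqref{eq:psi2}, $\psi''/x=1-k^2+\frac12\alpha^2u$. Since $1+k^2-2Hk=\eps^2+z^2$, we can rewrite \eqref{eq:second} as
\begin{equation}\label{eq:second2}
\tfrac12\alpha^2u+\frac{sj}x\le\eps^2+z^2 .
\end{equation}

\vskip 0.1in
\noindent
Step $(3)$: {\it A geodesic which bends passes through negative curvature}.
\vskip 0.1in

We claim that, with $\theta$ as in Lemma \ref{lem:num},
\begin{equation}\label{eq:j}
j\ge(\eps^2+\theta z^2)\,x .
\end{equation}
For any $\beta>0$ with $\beta^2\ge\frac23\alpha^2$, we have $Y(\tau)\ge\cosh\beta\tau/\cosh\beta t$. Taking first $\beta^2=\frac23\alpha^2$, we get $\frac12\int Y\ge\beta^{-1}\tanh\beta t\ge x$, because $\psi'\le1-\beta^2\psi^2$ by Lemma \ref{lem:num}(1). This accounts for the term $\eps^2x$.

Now take $\beta^2=\frac73\alpha^2\ge\eps^2+2H\eps$. Along $\gamma$ consider the functions
\[
h=-\ip{\gamma}{q}-1\ge0,\qquad m=-\ip{N}{q}-Hh ,
\]
which vanish at $q$. At $p$ we have $m=2x^2z$. Let $P$ be the length of the projection of the vector $q$ to $T_\gamma\Sigma$. Then
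\[
|h'|\le P,\qquad |m'|\le\mu P,\qquad P^2=2h+\eps^2h^2-2Hhm-m^2 .
\]
So $F(\tau)=\int_{-t}^\tau P$ satisfies $h\le F$ and $|m|\le\eps F$, and therefore $(F')^2\le2F+\beta^2F^2$. Integrating, we get $P(\tau)\le\beta^{-1}\sinh\beta(t+\tau)$, and thus
\[
2x^2z\le\frac1\beta\int_{-t}^t\mu\,\sinh\beta(t+\tau)\,d\tau .
\]
We exchange the roles of $p$ and $q$ and take the average:
\[
2x^2z\le\frac{\sinh\beta t}\beta\int_{-t}^t\mu\cosh\beta\tau\,d\tau .
\]
By the Cauchy--Schwarz inequality,
\begin{align*}
\frac12\int_{-t}^t\mu^2Y&\ge\frac1{2\cosh\beta t}\int_{-t}^t\mu^2\cosh\beta\tau\,d\tau\\
&\ge\frac{z^2x}{\cosh\beta t}\Big(\frac{\beta x}{\sinh\beta t}\Big)^3\ge z^2x\Big(\frac xt\Big)^3e^{-\beta^2t^2}=\theta z^2x .
\end{align*}
This proves \eqref{eq:j}.

Finally, we insert \eqref{eq:j} into \eqref{eq:second2}, divide by $\eps^2$, and use \eqref{eq:const} and \eqref{eq:z}:
\[
1.52\,u\le\frac{H}{2\eps}\,u\le1-s+\big(1-\tfrac38u\big)^2(1-\theta s).
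\]
This contradicts Lemma \ref{lem:num}(3).
\end{proof}

\subsection{Convex solutions}
For $\frac{19}{20}\le H\le1$, let $\Kcal_H$ be the class of closed convex sets in $\HH^3$ with nonempty smooth boundary of constant mean curvature $H$, on which $|A|^2\le2$. The last condition means $\mu\le\sqrt{1-H^2}$. In particular $\Kcal_1$ consists of horoballs.

\begin{lem}\label{lem:compact}
Let $K_i\in\Kcal_{H_i}$ with $H_i\to H$. If $K_i$ converges in the local Hausdorff topology to a set $K$ other than $\emptyset$ and $\HH^3$, then $K\in\Kcal_H$ and the boundaries converge smoothly.
\end{lem}

\begin{proof}
Each point of $\partial K$ is a limit of points of $\partial K_i$. Around these points $\partial K_i$ contains a graph of a fixed size, with uniform bounds on all derivatives. A limit of such graphs lies in $K$ and is not planar, so the convex set $K$ has interior points. Consequently, near each point of $\partial K$, the whole of $\partial K_i$ is a single graph for large $i$, and the lemma follows.
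\end{proof}

\begin{lem}\label{lem:compare}
Let $K_1\in\Kcal_{H_1}$ and $K_2\in\Kcal_{H_2}$, where $H_2\le H_1<1$. If $\partial_\infty K_2\subset\partial_\infty K_1$, then $K_2\subset K_1$.
\end{lem}

\begin{proof}
By \eqref{eq:outer} and the convexity of $K_1$, the distance to $K_1$ has a finite supremum $r$ on $K_2$. Suppose $r>0$. After applying isometries and passing to a limit by Lemma \ref{lem:compact}, we may assume that $K_2$ touches $\partial\Ncal_r(K_1)$ from inside. Let $\kappa_1,\kappa_2\ge0$ be the principal curvatures at the corresponding point of $\partial K_1$, and let $\sigma=\tanh r$. Then
\[
H_2\ge\frac12\sum_i\frac{\kappa_i+\sigma}{1+\kappa_i\sigma}=H_1+\frac\sigma2\sum_i\frac{1-\kappa_i^2}{1+\kappa_i\sigma}>H_1+\frac\sigma2\cdot\frac{2-|A|^2}{1+\sigma}\ge H_1,
\]
where the strict inequality holds because some $\kappa_i$ is less than $1$. This is a contradiction.
\end{proof}

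\begin{pro}\label{pro:closed}
Let $\frac{19}{20}\le H<1$. Every $M\in\QF(S)$ contains a closed embedded surface of constant mean curvature $H$, isotopic to $S$, whose lift satisfies \eqref{eq:CA}.
\end{pro}

\begin{proof}
We show that the set of such $M$ is nonempty, open and closed. If $M$ is Fuchsian, we take the surface at distance $r_H$ from the totally geodesic one. On its lift $x=\eps^{-1}\sinh\eps t\ge t\ge\psi(t)$.

Suppose $M$ contains such a surface. By Proposition \ref{pro:CA}, its Jacobi operator $-\Delta+2(\eps^2-\mu^2)$ is invertible. So it deforms to a surface of the same mean curvature in every nearby manifold. For these surfaces \eqref{eq:CA} holds when $t$ is below a fixed small number, by \eqref{eq:taylor} and $\max\mu<\eps$. It holds when $t$ is above a fixed large number, because $\psi$ is bounded and the lifts are uniformly quasi-isometrically embedded. The remaining pairs form a compact set modulo $\pi_1(S)$, on which the inequality is strict for $M$ by Proposition \ref{pro:CA}. Thus our set is open.

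Let $M_i\to M=\HH^3/\Gamma$, with $M_i$ in our set, and let $K_i\in\Kcal_H$ be the regions bounded by the lifts. Writing $E_i=\partial_\infty K_i$, we have
\begin{equation}\label{eq:sandwich}
C(E_i)\subset K_i\subset\Ncal_{r_H}\big(C(E_i)\big).
\end{equation}
By Lemma \ref{lem:compact}, a subsequence converges to a $\Gamma$-invariant $K\in\Kcal_H$ with $\partial_\infty K=\overline\Omega_-$. The normal rays identify $\partial K$ with $\Omega_+$ equivariantly, so $\partial K/\Gamma$ is a closed embedded surface isotopic to $S$. Condition \eqref{eq:CA} passes to the limit, since intrinsic distance is lower semicontinuous and $\psi$ is nondecreasing.
\end{proof}

\begin{pro}\label{pro:continuum}
Let $E\ne S^2_\infty$ be a continuum with more than one point. For each $H\in[\frac{19}{20},1)$ there is a unique $K_H(E)\in\Kcal_H$ with asymptotic boundary $E$. Its closure in the closed ball depends continuously on $(H,E)$. For fixed $E$, the surfaces $\partial K_H(E)$ are pairwise disjoint, and they fill the complement of the interior of $K_{19/20}(E)$.
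\end{pro}

\begin{proof}
By \S\ref{subsec:qf}, $E$ is a limit of sets $E_i=\overline\Omega_-$ belonging to quasi-Fuchsian groups. Existence follows from Proposition \ref{pro:closed}, \eqref{eq:sandwich} and Lemma \ref{lem:compact}. Uniqueness follows from Lemma \ref{lem:compare}. Continuity then follows from uniqueness and the same compactness argument.

By Lemma \ref{lem:compare} the sets $K_H(E)$ increase with $H$, and by the maximum principle their boundaries are disjoint. If they did not exhaust $\HH^3$ as $H\to1$, they would converge to a horoball containing $C(E)$; but a horoball contains no complete geodesic. By continuity, each point outside $K_{19/20}(E)$ therefore lies on some $\partial K_H(E)$.
\end{proof}

\subsection{Uniqueness and the foliation}
It remains to compare an arbitrary solution with the convex one. We do this by moving the curve at infinity.

\begin{proof}[Proof of Theorem \ref{thm:plateau}]
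Let $E=\overline\Omega_-$. The surface $\partial K_H(E)$ spans $\Lambda$, it is homeomorphic to $\Omega_+$, and it satisfies the stated curvature bound. Let $\partial K$ be any $H$-surface spanning $\Lambda$. Choose conformal maps $\phi_\pm$ from the unit disc onto $\Omega_\pm$, and for $0<\tau<1$ put
\[
E_\tau=\phi_-(\{|\zeta|\le\tau\}),\qquad E^\tau=S^2_\infty\setminus\phi_+(\{|\zeta|<\tau\}).
\]
Both families converge to $E$ as $\tau\to1$.

For small $\tau$, the set $K_H(E_\tau)$ lies in a small Euclidean neighborhood of $\phi_-(0)$ by \eqref{eq:outer}, hence in the interior of $K$. Let $\tau$ increase. Since $E_\tau$ is a compact subset of $\Omega_-$, a first contact with $\partial K$ would occur at a point of $\HH^3$. Then $\partial K_H(E_\tau)$ would be a component of $\partial K$. This is impossible, because $\partial K_H(E_\tau)$ is noncompact and does not accumulate on $\Lambda$. So $K_H(E_\tau)\subset K$ for all $\tau<1$, and $K_H(E)\subset K$.

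In the same way, for small $\tau$ the complement of $K_H(E^\tau)\supset C(E^\tau)$ lies in a small neighborhood of $\phi_+(0)$, so $K$ lies in the interior of $K_H(E^\tau)$. Since $E$ lies in the interior of $E^\tau$, a first contact would again occur in $\HH^3$, and is again impossible. Hence $K\subset K_H(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:foliation}]
Let $M=\HH^3/\Gamma$ and $H\ge\frac{19}{20}$. Proposition \ref{pro:closed} provides $\Sigma_H$. The full lift of any closed embedded surface of constant mean curvature $H$ which separates the ends spans the limit set, so it equals $\partial K_H(\overline\Omega_-)$ by Theorem \ref{thm:plateau}. By Proposition \ref{pro:continuum}, the surfaces $\Sigma_H$ are disjoint and fill the positive side of $\Sigma_{19/20}$.

By the implicit function theorem they depend smoothly on $H$, and their normal speed $f$ satisfies $-\Delta f+2(\eps^2-\mu^2)f=2$. At a minimum of $f$ this forces $f>0$, so the foliation is smooth. The negative end is treated in the same way. The last assertion follows from \eqref{eq:outer}, since $r_{19/20}=\frac12\log39$.
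\end{proof}

\section{The Transition at $H_0$}\label{sec:threshold}

\subsection{Preparation}\label{subsec:prep}
We work in the upper half-space model, with height $y$. For $0<H<1$ and $0\le y\le1$, put
\[
\nu(y)=y^2-H(1-y^2),\qquad x(y)=\int_y^1\frac{\nu}{\sqrt{1-\nu^2}}\ .
\]
The curve $\{(\pm x(y),y)\}$ is smooth at its top point $(0,1)$. It has unit normal $(\pm\sqrt{1-\nu^2},\nu)$ and Euclidean curvature $\nu'=2(1+H)y$, so it is an arc of an elastica. Let $Z_H$ be the horizontal cylinder over it. The hyperbolic principal curvatures of $Z_H$ are
\[
\kappa_1=y\nu'-\nu,\qquad\kappa_2=-\nu ,
\]
so $Z_H$ has constant mean curvature $H$. It is one of the classical surfaces invariant under a parabolic group (see \cite{dCD83,Gom87}).

The half-width $x(0)$ of the base decreases strictly with $H$. The substitution $y=\cos\phi$ gives $x(0)=(2\mathbf E(k)-\mathbf K(k))/2k$, where $k^2=(1+H)/2$. So $x(0)$ vanishes exactly at $H=H_0$. For $H<H_0$ the cylinder $Z_H$ is embedded and bounds a tunnel over a strip. For $H=H_0$ the strip shrinks to a line, and we will need the radii of the balls inscribed in the tunnel.

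We use the following standard formula, in which $g$ is the hyperbolic metric. Suppose that a ball with center $o$ and radius $\rho$ is tangent from inside to a surface whose principal curvatures satisfy $\kappa_i<\coth\rho$ at the point of tangency. Let $d$ be the distance to a small piece of the surface around that point, and let $\sigma=\tanh\rho$. Then $d$ is smooth near $o$, and
\begin{equation}\label{eq:riccati}
g-\sigma\Hess d\ \text{ has eigenvalues }\ \frac{1-\sigma^2}{1-\kappa_i\sigma}\ \text{ on }(\nabla d)^\perp\subset T_o\HH^3 .
\end{equation}

\begin{lem}\label{lem:rho}
There is a $C^1$ function $\rho$ on $[0,\infty)$, bounded between two positive constants, with $\coth\rho(0)=2H_0+1$ and $\rho'(0)=1$, and with the following properties on $(0,\infty)$. It is smooth, $|\rho'|<1$, and, with $\sigma=\tanh\rho$, the quantities
\[
w_1=\frac{1-\rho'^2}{1-\rho'^2-\sigma\rho''},\qquad w_2=\frac1{1-\sigma\rho'}
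\]
satisfy $0<w_1<w_2$ and $w_1+w_2=2(1-H_0\sigma)/(1-\sigma^2)$.
\end{lem}

\begin{proof}
Let $H=H_0$. The circle tangent to the curve at the two points $(\pm x(y),y)$ has Euclidean radius $a=x/\sqrt{1-\nu^2}$ and center $(0,b)$, where $b=y-a\nu$. The function $\sqrt{1-\nu^2}/\nu'-x$ vanishes at $y=1$ and has derivative $\sqrt{1-\nu^2}\,(1/\nu')'<0$. Hence $a\nu'<1$ for $0<y<1$. Differentiation gives
\[
b'=\frac{1-a\nu'}{1-\nu^2}>0,\qquad a'=-\nu b' .
\]
So $b+a$ and $b-a$ both increase strictly from $0$. The circle is therefore a hyperbolic circle, of radius $\rho=\tanh^{-1}(a/b)$ and with center at height $\sqrt{b^2-a^2}$. We regard $\rho$ as a function of $\tau=\text{const}-\frac12\log(b^2-a^2)$, normalized so that $\tau\to0$ as $y\to1$. Then $d\rho/d\tau=(\nu+\sigma)/(1+\nu\sigma)$. Moreover $\sigma\to1/(2H_0+1)$ as $y\to1$, and $\sigma\to H_0$ as $y\to0$. This gives the assertions on $\rho$ and $\rho'$.

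We have $\kappa_2<\kappa_1<y/a-\nu=\coth\rho$. On the symmetry plane, the distance to either half of $Z_{H_0}$ is locally $\rho(\tau)$, and $\Hess\tau=g-d\tau^2$. So \eqref{eq:riccati} gives $w_i=(1-\kappa_i\sigma)/(1-\sigma^2)$, and the lemma follows.
\end{proof}

\subsection{Above the threshold}
In this subsection $H_0<H<1$, $\Sigma=\partial K$ is an $H$-surface spanning a Jordan curve, and $U=\HH^3\setminus K$. The next proposition says that $U$ cannot wind around a geodesic with endpoints in $\Omega_-$, except close to it.

\begin{pro}\label{pro:koebe}
There is a constant $R_0=R_0(H)$ with the following property. Let $\ell$ be a geodesic with both endpoints in $\Omega_-$, let $r$ be the distance from $\ell$, and let $\varphi$ be the multivalued angle around $\ell$. Then $\varphi$ has a continuous branch on $(U\cap\{r>R_0\})\cup\overline\Omega_+$.
\end{pro}

\begin{proof}
Fix a branch of $\varphi$ on the closed disc $\overline\Omega_+$. Write $\rho_0=\rho(0)$. For $R>0$, an \emph{$R$-ball} is an open ball whose center $o$ satisfies $r(o)\ge R+\rho_0$, and whose radius is
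\[
\Psi(o)=\rho\big(r(o)-R-\rho_0\big).
\]
Every $R$-ball lies in $\{r>R\}$. Given a branch of $\varphi$ on some set, we say that two points of this set are \emph{mismatched} in a ball containing them if no continuous branch on the ball takes the given values at both.

We call $R$ \emph{good} if our branch extends continuously to $(U\cap\{r>R\})\cup\overline\Omega_+$, with no mismatched pair in any $R$-ball. The region $\{r\ge\text{const}\}$ has negative mean curvature, so $r$ has no local maximum on $\overline U\setminus\ell$. Hence every component of $U\cap\{r>R\}$ accumulates on $\overline\Omega_+$, and the extension is unique. It follows that a decreasing limit of good numbers is good. All large $R$ are good, because our branch extends to a neighborhood of $\overline\Omega_+$ in the closed ball. So it is enough to show the following: if $R$ is good and $R\ge R_0(H)$, then all slightly smaller numbers are good.

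\vskip 0.1in
\noindent
Step $(1)$: {\it The branch extends continuously to $\overline U\cap\{r\ge R\}$}.
\vskip 0.1in

Every point $p$ of this set lies in the closure of $U\cap\{r>R\}$. It has arbitrarily small neighborhoods which meet $U\cap\{r>R\}$ in a connected set, except possibly when $p\in\Sigma$, $r(p)=R$ and $N(p)=-\nabla r$. In that case the Hessian of $r|_\Sigma$ at $p$ is $A+\Hess r$, and near $p$ the set $U\cap\{r>R\}$ is a union of intervals over $\Sigma\cap\{r>R\}$.

If the Hessian is positive definite, this set is again connected. If not, some normal curvature at $p$ is at most $-\tanh R$. In the orthogonal direction $e$, the normal curvature is then at least
\[
2H+\tanh R>2H_0+1=\coth\rho_0 ,
\]
provided $R_0$ is large. So $r|_\Sigma$ is strictly convex along the coordinate lines parallel to $e$. In a thin coordinate rectangle, every point of $\Sigma\cap\{r>R\}$ can therefore be joined within this set to one of the two halves of the line through $p$. Both halves enter the $R$-ball of radius $\rho_0$ tangent to $\Sigma$ at $p$. Since $R$ is good, the branch has the same limit at $p$ along both.

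\vskip 0.1in
\noindent
Step $(2)$: {\it The closure of an $R$-ball contains no mismatched pair}.
\vskip 0.1in

Suppose that $p_1,p_2\in\overline U$ are mismatched in the closed $R$-ball with center $o$. Let $U_i$ be the part of $U$ in a small neighborhood of $p_i$. Since $R$ is good, no $R$-ball with center near $o$ meets both $U_1$ and $U_2$.

Assume first that $r(o)=R+\rho_0$. Move the center a small distance $\delta$ away from $\ell$. Since $\rho'(0)=1$, the point of the closed ball nearest to $\ell$ moves by $o(\delta)$, and each other point of the old closed ball lies in the new ball, at depth at least a constant times $\delta$. So one of our two points, say $p_1$, is the point nearest to $\ell$, and the open ball misses $U_1$. Thus $p_1\in\Sigma$ and $N(p_1)=-\nabla r$. The Hessian of $r|_\Sigma$ at $p_1$ has positive trace. Hence, in two opposite directions, the level set $\{r=R\}$ enters $U_1$ to second order. Slide the center a distance $t$ along its level set, in one of these two directions for which its distance to $p_2$ does not increase to first order. Then move it away from $\ell$ by $\delta=Lt^2$. For $L$ large and $t$ small the new ball meets both $U_1$ and $U_2$, a contradiction.

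Now assume that $r(o)>R+\rho_0$, so that $|\nabla\Psi|<1$. If the open ball met one $U_i$, we could move its center toward the other point and meet both. So the ball is tangent to $\Sigma$ from inside at $p_1$ and $p_2$. We shrink $U_i$, keeping the tangency, so that both principal curvatures at $p_i$ decrease by $(H-H_0)/2$. The mean curvature at $p_i$ becomes $H'=(H+H_0)/2$, and the distance $d_i$ to $U_i$ becomes smooth near $o$.

The function $\max(d_1,d_2)-\Psi$ has a local minimum at $o$. So there are $\lambda_1,\lambda_2\ge0$ with $\lambda_1+\lambda_2=1$ such that
\[
\textstyle\sum\lambda_i\nabla d_i=\nabla\Psi,\qquad\sum\lambda_i\Hess d_i\ge\Hess\Psi\quad\text{on }\Pi=(\nabla d_1-\nabla d_2)^\perp .
\]
The differentials of $d_1$, $d_2$ and $\Psi$ agree on $\Pi$. On this plane consider the quadratic forms
\[
\tilde g=g-d\Psi^2,\qquad Q_i=\tilde g-\sigma\Hess d_i,\qquad Q=\tilde g-\sigma\Hess\Psi ,
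\]
where $\sigma=\tanh\Psi(o)$. Orthogonal projection is an isometry from $(\Pi,\tilde g)$ to $(\nabla d_i)^\perp$. So by \eqref{eq:riccati}, $Q_i$ is positive definite and $\tr(Q_i^{-1}\tilde g)=2(1-H'\sigma)/(1-\sigma^2)$. This trace is a convex decreasing function of the form, and $Q\ge\lambda_1Q_1+\lambda_2Q_2$. Hence
\begin{equation}\label{eq:upper}
\tr(Q^{-1}\tilde g)\le\frac{2(1-H'\sigma)}{1-\sigma^2}.
\end{equation}

On the other hand, $\Hess r$ lies between $\tanh r\,(g-dr^2)$ and $\coth r\,(g-dr^2)$. So, with $\eta=\coth R-1$,
\begin{align*}
\tilde g&=(1-\rho'^2)\,dr^2+(g-dr^2),\\
Q&\le w_1^{-1}(1-\rho'^2)\,dr^2+(w_2^{-1}+\eta)(g-dr^2).
\end{align*}
Both right sides are diagonal in an orthonormal basis of $\Pi$ with one vector in $\ker dr$. With $\hat w_2=(w_2^{-1}+\eta)^{-1}$, Lemma \ref{lem:rho} gives
\[
\tr(Q^{-1}\tilde g)\ge\min(w_1,\hat w_2)+\hat w_2\ge\frac{2(1-H_0\sigma)}{1-\sigma^2}-2\eta w_2^2 .
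\]
Here $\sigma$ stays in a compact subinterval of $(0,1)$, and $w_2$ is bounded. So this contradicts \eqref{eq:upper} once $R_0$ is large in terms of $H-H_0$.

\vskip 0.1in
\noindent
Step $(3)$: {\it Conclusion}.
\vskip 0.1in

By Step (1) our branch is continuous on the compact set $(\overline U\cap\{r\ge R\})\cup\overline\Omega_+$, so it extends to a neighborhood of this set in the closed ball. That neighborhood contains $U\cap\{r>R'\}$ for $R'$ close to $R$. Suppose there were mismatched pairs in $R'$-balls, with $R'\uparrow R$. The balls cannot leave every compact set, for they would then shrink to a point of $\overline\Omega_+$. So a subsequence of the pairs converges to a mismatched pair in a closed $R$-ball, contrary to Step (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(1)]
Let $C=C(\overline\Omega_-)$. A point of $\partial C$ lies within distance $2$ of a geodesic with endpoints in $\Omega_-$. By Proposition \ref{pro:koebe}, every circle of radius $R_0+1$ around this geodesic meets $K$. The point also lies within distance $r_H+1$ of $U$, by \eqref{eq:outer}. So it is at bounded distance from $\Sigma$.

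Conversely, by \eqref{eq:outer} it is enough to bound the depth in $C$ of a point $o\in U$. Take $o$ as the center of the ball model, and suppose that its depth is large. Then $\Omega_-$ is $\delta$-dense in $S^2_\infty$, with $\delta$ small.

Let $V_1$ and $V_2$ be the convex regions bounded by equidistant surfaces of mean curvature $\frac12$ which are tangent at $o$ to the equatorial plane, one on each side. Their asymptotic boundaries are the polar caps of angular radius $\pi/3$. Let $W_i$ be the component of $U\cap\operatorname{int}V_i$ adjacent to $o$. Since $H>\frac12$, \eqref{eq:mp} shows that $W_i$ is not relatively compact. So it accumulates at some point $\zeta_i\in\overline\Omega_+\cap\partial_\infty V_i$.

Choose distinct points $a_1,\dots,a_m\in\Omega_-$, each within $\delta$ of the equator, which go once around it in steps of size at most $4\delta$. Let $\ell_j$ be the geodesic from $a_j$ to $a_{j+1}$, with indices modulo $m$. If $\delta$ is small in terms of $R_0$, the sets $\Ncal_{R_0}(\ell_j)$ miss $V_1\cup V_2$. By Proposition \ref{pro:koebe}, the angle $\varphi_j$ around $\ell_j$ has a continuous branch on $W_1\cup\{o\}\cup W_2\cup\overline\Omega_+$.

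On the sphere, $d\varphi_j=d\arg\frac{\zeta-a_j}{\zeta-a_{j+1}}$, so $\sum d\varphi_j=0$ there. Hence $\sum\varphi_j$ takes the same value at $\zeta_1$ and $\zeta_2$. But on the connected set $\{\zeta_1\}\cup W_1\cup\{o\}\cup W_2\cup\{\zeta_2\}$, each $\varphi_j$ agrees with a continuous branch on the simply connected set $\overline V_1\cup\overline V_2$. The sum of these branches changes by $\pm2\pi$ from one polar cap to the other, because the closed curve $\bigcup\overline\ell_j$ winds once around the polar axis. This is a contradiction.
\end{proof}

\subsection{Below the threshold}
We will use the standard existence and regularity theory for sets of prescribed mean curvature (see \cite{Mag12}), in the following form. Let $X_-$ and $X_+$ be disjoint closed regions of a quasi-Fuchsian manifold which contain neighborhoods of the negative and the positive end. Assume that $X_-$ has mean curvature less than $H$, and that the complement of $X_+$ has mean curvature greater than $H$, possibly with convex corners. Then the functional $\Area(\partial K)-2H\Vol(K\setminus X_-)$ has a minimizer among the sets $K$ which contain $X_-$ and miss the interior of $X_+$. Its boundary is a closed smooth embedded surface of constant mean curvature $H$, disjoint from $X_\pm$. When the data converge smoothly, a subsequence of these boundaries converges smoothly, with multiplicity one.

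The boundary of a minimizer is homologous to $S$, and each component represents $0$ or $\pm[S]$. So some component separates the two ends, with its normal pointing to the positive end.

\begin{proof}[Proof of Theorem \ref{thm:threshold}(2)]
Fix $H'$ with $0<H<H'<H_0$, and let $w>0$ be the half-width of the base of $Z_{H'}$. Rotate the profile of $Z_{H'}$ about a vertical axis at a large distance $L$. We obtain a circular tunnel $\Tcal$ of height $1$ over the annulus $\{L-w\le|\zeta|\le L+w\}\subset\C$. Its mean curvature is $H'+O(1/L)>H$.

Consider the slit annulus
\[
\{L-\tfrac w2<|\zeta|<L+\tfrac w2\}\setminus\{\operatorname{Re}\zeta>0,\ |\operatorname{Im}\zeta|\le\eta\}.
\]
For small $\eta$ it contains two complex conjugate closed round discs $\Delta_1$ and $\Delta_2$, on the two sides of the slit, whose convex hulls are at distance less than $2r_H$. We round the corners and apply the construction of \S\ref{subsec:qf}. This gives a quasi-Fuchsian manifold $M=\HH^3/\Gamma$ such that
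\begin{itemize}
\item $\overline\Omega_-$ lies in the interior of the base of $\Tcal$ and misses the ray $[0,\infty]$;
\item $\Omega_-$ contains $\Delta_1$, $\Delta_2$ and the points $\pm iL$;
\item the closure $X$ of $\HH^3\setminus\Tcal$ projects injectively to $M$.
\end{itemize}
Let $X_-$ be the region beyond a distant leaf of the foliation of the negative end. Let $X_+$ be the union of the image of $X$ with the region beyond a distant leaf, transverse to $\partial X$, in the positive end. Minimizing as above, we get a connected surface $\Sigma\subset M$ of constant mean curvature $H$ which separates the ends. Its full lift bounds a region $K$. Since $X$ is connected, misses $\partial K$ and accumulates on $\Omega_+$, we have $K\subset\Tcal$.

The point at height $L$ above $\zeta=0$ is at distance at least $\log L$ from $\Tcal$, hence from $\partial K$. It lies on the geodesic from $-iL$ to $iL$, and $C(\overline\Omega_-)$ lies between the hemispheres of radii $L\pm w$. So the point is at distance $O(1/L)$ from $\partial C(\overline\Omega_-)$. Letting $L\to\infty$ proves the first assertion.

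Next we claim that $\Sigma$ is not homeomorphic to $S$. Otherwise its projection to $S$, having degree one, would be a homotopy equivalence. Then $\partial K$ would be a disc, and $K$ would be simply connected. By \eqref{eq:inner}, $K$ contains the complete geodesic perpendicular to the planes over $\partial\Delta_1$ and $\partial\Delta_2$. Close this geodesic up by an arc in $\Omega_-$, and push the resulting loop slightly into $K$. It crosses the vertical quarter-plane over $[0,\infty]$ exactly once, so it has linking number $\pm1$ with the boundary of the quarter-plane in the closed ball. But this boundary, which consists of the vertical axis and $[0,\infty]$, is disjoint from $K$, and the loop is null-homotopic in $K$. This proves the claim.

Finally, suppose that every $M'\in\QF(S)$ contains only one closed connected embedded surface $\Sigma(M')$ of constant mean curvature $H$ which separates the ends. Then $\Sigma(M')$ is a boundary component of each minimizer between the leaves of mean curvatures $\pm\frac{19}{20}$. These leaves vary continuously with $M'$, so by the smooth convergence of minimizers the genus of $\Sigma(M')$ is locally constant. It equals the genus of $S$ when $M'$ is Fuchsian, and $\QF(S)$ is connected. This contradicts the claim, and the theorem is proved.
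\end{proof}

\end{document}
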